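\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Multiplication maps of linear systems on smooth projective toric threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\L}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\s}{\sigma}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\begin{abstract}
We show that on a smooth projective toric threefold $X$ the map
$H^0(X,\L) \otimes H^0(X,\M) \to H^0(X, \L \otimes \M)$ is surjective for all
but finitely many pairs consisting of an ample line bundle $\L$ and a globally
generated line bundle $\M$. In any dimension, we prove surjectivity for all such
$\M$ when $\L$ has degree at least two on each invariant surface and large degree
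on each invariant threefold.
\end{abstract}

\maketitle

The purpose of this note is to establish the two theorems below. We write
$\mu(\L,\M)$ for the multiplication map
$H^0(X,\L) \otimes H^0(X,\M) \to H^0(X, \L \otimes \M)$.

\begin{thm}\label{thm:three}
Let $X$ be a smooth projective toric threefold. Among the pairs
$(\L,\M)\in \mathrm{Pic}(X)^2$ with $\L$ ample and $\M$ generated by global
sections, there are at most finitely many for which $\mu(\L,\M)$ is not
surjective. In particular, the dimension of the cokernel is bounded by a constant
depending only on $X$.
\end{thm}

\begin{thm}\label{thm:any}
Let $X$ be a smooth projective toric variety of any dimension. There is a
constant $C(X)$ with the following property. If $\L$ is ample,
$\L^2\cdot V\geq 2$ for every invariant surface $V\subset X$, and
$\L^3\cdot V\geq C(X)$ for every invariant threefold $V\subset X$, then
$\mu(\L,\M)$ is surjective for every $\M$ generated by global sections.
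\end{thm}

Theorem \ref{thm:three} is effective. Let $v_1,\dots,v_n$ be the primitive
generators of the rays of the fan, let $\delta=\max|\det(v_i,v_j,v_k)|$, and let
$w(\L)$ be the largest width of the polytope of $\L$ with respect to one of the
$v_i$. We shall see that $\mu(\L,\M)$ is surjective as soon as there is a
non-trivial globally generated line bundle $\B$ such that
\begin{itemize}
\item[(a)] $\L\otimes\B^{-(12\delta+1)}$ is ample, or
\item[(b)] $\M\otimes\B^{-4w(\L)}$ is globally generated.
\end{itemize}
For instance, $\mu(\L,\M^k)$ is surjective for \emph{every} pair $(\L,\M)$ once
$k\geq 4w(\L)$.

Oda \cite{oda} asked whether $\mu(\L,\M)$ is always surjective when $X$ is
smooth, $\L$ is ample and $\M$ is globally generated. Fakhruddin \cite{fak}
proved this for surfaces and raised the question of higher dimensions. Haase,
Nill, Paffenholz and Santos \cite{hnps} extended his theorem to singular
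surfaces. In higher dimensions, surjectivity is known for towers of projective
bundles (Ikeda \cite{ikeda}; see also \cite{cll}), and when each edge of the
polytope of $\L$ is at least $\dim X$ times as long as the corresponding edge for
$\M$ (Haase and Hofmann \cite{hh}). On smooth threefolds, the case in which $\M$
is a power of $\L$ has recently been settled: see Curtis and Liu \cite{cl}, who
attribute the first proof to an AI-generated paper communicated by Micha{\l}ek.

Theorem \ref{thm:three} stops short of a full answer to Oda's question for
threefolds. We know of no exceptional pair, but we have not been able to prove
that there is none.

\section{}

Throughout, $X=X(\Delta)$ is a smooth projective toric variety of dimension
$d\geq2$, with character lattice $M$ and dual lattice $N$; our reference for
toric geometry is \cite{fulton}. The $v_i\in N$ are the primitive generators of
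the rays of $\Delta$, and $\delta$ is the largest absolute value of the
determinant of $d$ of them.

For a polytope $P\subset M_{\R}$ and $\xi\in N_{\R}$, let $h_P(\xi)$ be the
minimum of $\xi$ on $P$, and $P^\xi$ the face on which it is attained. Both are
additive under Minkowski sum. An \emph{edge vector} of a lattice polytope is a
primitive lattice vector parallel to one of its edges. We call a lattice polytope
\emph{nef} if its normal fan is refined by $\Delta$, and \emph{ample} if its
normal fan is $\Delta$. These are the polytopes of the globally generated,
resp.\ ample, line bundles. A nef polytope $Q$ is defined by the inequalities
$\la u,v_i\ra\geq h_Q(v_i)$, and each of its normal cones is a union of cones of
$\Delta$ of the same dimension. Hence, for $P$ ample, $Q$ nef and any $\xi$,
\begin{equation}\label{eq:edges}
\text{every edge vector of $Q^\xi$ is an edge vector of $P^\xi$.}
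\end{equation}

We always put $S=Q\cap M$. A \emph{hole} of $(P,Q)$ is a lattice point of $P+Q$
outside $P+S$. The multiplication map is surjective exactly when there are no
holes. We call an ample polytope $P$ \emph{good} if $P+Q=P+S$ for every nef $Q$.
This equality, which concerns all real points, is the convex-normality of pairs
defined in \cite{hh}, following Gubeladze \cite{gub}.

We begin with three lemmas that are needed for both theorems.

\begin{lem}\label{lem:tri}
Let $G$ be a lattice polygon. It has a triangulation, whose vertices are all its
lattice points, with the following property. If a convex set $Z$ contains a
translate of $[0,2u]$ for every edge vector $u$ of $G$, then $Z$ contains a
translate of $-\s$ for every triangle $\s$.
\end{lem}

\begin{proof}
Let $E$ be the convex hull of the edge vectors of $G$, taken with both signs. By
convexity, $Z$ contains a translate of $[0,2u]$ for all $u\in E$, and hence a
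translate of $[0,u]+[0,u']$ for all $u,u'\in E$. So it suffices to find a
triangulation in which every triangle has two sides given by vectors of $E$. We
use induction on the number of lattice points. In each of two cases we cut
such triangles off $G$, leaving a lattice polytope $G'$ (possibly of smaller
dimension) whose edge vectors lie in $E$.

Suppose first that at some vertex, which we take to be $0$, the edge vectors
$e,f$ pointing along the edges have $|\det(e,f)|=q\geq2$. Let $G'$ be the convex
hull of the other lattice points of $G$. Let $e=u_0,u_1,\dots,u_m=f$ be the
consecutive lattice points on the part of its boundary facing $0$. They lie in
the triangle with vertices $0,e,f$, so they lie in $E$. The triangles with
vertices $0,u_i,u_{i+1}$ are unimodular, and together with $G'$ they subdivide
$G$. In particular $m\geq2$.

Write $qu_i=a_ie+b_if$ with integers $a_i,b_i\geq0$. Then
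$\alpha=a_i-a_{i+1}$ and $\beta=b_{i+1}-b_i$ are non-negative, and
\[
q=a_ib_{i+1}-a_{i+1}b_i=\alpha b_i+\beta a_i=\alpha b_{i+1}+\beta a_{i+1}.
\]
Since $m\geq2$, one of $u_i,u_{i+1}$ has both coefficients positive. So
$\alpha+\beta\leq q$, and $u_{i+1}-u_i\in E$. The other edges of $G'$ are
contained in edges of $G$.

Now suppose that all vertices are unimodular. Choose coordinates in which
$[0,\ell]\times\{0\}$ is an edge and the adjacent edges have directions $(0,1)$
and $(a,1)$. Then $G'=G\cap\{x_2\geq1\}$ is a lattice polytope with edges
parallel to edges of $G$. The rest of $G$ consists of a row of unit squares and a
triangle of height one (either may be absent). It can be cut into unimodular
triangles, each having a side $(1,0)$ and a side $(j,1)$ with $j$ between $0$ and
$a$.
\end{proof}

For a lattice polytope $Q$, let $\Gamma$ be the union of the faces $Q^\xi$ with
$\xi\neq0$. Thus $\Gamma$ is the boundary of $Q$ if $\dim Q=d$, and is $Q$
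otherwise. The next lemma does not involve the fan.

\begin{lem}\label{lem:degree}
Let $P\subset M_{\R}$ be a polytope and $z\in M_{\R}$. Let $\Gamma$ be
triangulated so that each $Q^\xi$, $\xi\neq0$, is a subcomplex. Assume that
\begin{itemize}
\item[$(*)$] for every $\xi\neq0$ and every simplex $\s\subset Q^\xi$, there is a
point $y$ with $y-\s\subset P$ and $\la y,\xi\ra\leq\la z,\xi\ra$.
\end{itemize}
Suppose that for each vertex $s$ of the triangulation we are given
$\xi_s\in N_{\R}$ with $\la z-s,\xi_s\ra<h_P(\xi_s)$. Then every element of
$N_{\R}$ is a non-negative combination of the $\xi_s$, with $s$ running over the
vertices of a single simplex.
\end{lem}

\begin{proof}
By the choice of the $\xi_s$,
\begin{equation}\label{eq:fit}
y-\s\subset P\quad\text{implies}\quad \la z-y,\xi_s\ra<0
\ \text{ for all vertices $s$ of $\s$.}
\end{equation}
Let $F:\Gamma\to N_{\R}$ be affine on each simplex, with $F(s)=\xi_s$. Let
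$\xi\neq0$ and $x\in\s\subset Q^\xi$. For $y$ as in $(*)$ we have
$\la z-y,F(x)\ra<0\leq\la z-y,\xi\ra$. So $F(x)$ is not a non-negative multiple
of $\xi$.

Identify $M_{\R}$ with $N_{\R}$ by an inner product, and take a sphere centred at
$0$ with $Q$ strictly inside. For $u$ on the sphere, let $x(u)$ be the nearest
point of $Q$. It depends continuously on $u$ and lies in $Q^{\xi}$ for
$\xi=x(u)-u$. Hence the segment from $F(x(u))$ to $u-x(u)$ misses $0$, and so
does the segment from $u-x(u)$ to $u$. Therefore $u\mapsto F(x(u))/|F(x(u))|$ is
a map of spheres of degree one, and it is surjective.
\end{proof}

The rounding in the following proof is that of Cook, Gerards, Schrijver and
Tardos \cite{cgst}.

\begin{lem}\label{lem:round}
Let $P_1,B,Q$ be nef, and let $P=P_1+kB$ with $k\geq d(d+1)\delta$ an integer.
Let $c$ be the centroid of $kB$ and $\Lambda$ the linear span of $B-B$. If $z$
lies in both $P_1+c+Q$ and $P+S+\Lambda$, then $z\in P+S$.
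\end{lem}

\begin{proof}
Choose $x\in Q$ with $z-x\in P_1+c$, and $s\in S$ with $z-s\in P+\Lambda$.
Consider the cone of all $u$ such that each $\la u,v_i\ra$ is either zero or of
the same sign as $\la s-x,v_i\ra$. It is pointed, and each of its extremal rays
is orthogonal to $d-1$ independent vectors $v_{i_1},\dots,v_{i_{d-1}}$. Such a
ray is generated by the element $g=\pm\det(v_{i_1},\dots,v_{i_{d-1}},\cdot)$ of
$M$, and $|\la g,v_i\ra|\leq\delta$ for all $i$. Write $s-x=\sum\lambda_jg_j$
with $\lambda_j\geq0$, using at most $d$ of these generators, and put
\[
s'=s-\sum\lfloor\lambda_j\rfloor g_j
  =x+\sum(\lambda_j-\lfloor\lambda_j\rfloor)g_j\in M.
\]
For every $i$, the number $\la s',v_i\ra$ lies between $\la x,v_i\ra$ and
$\la s,v_i\ra$, and differs from the former by at most $d\delta$. In particular
$s'\in S$.

We check that $z-s'$ satisfies the inequalities defining $P$. If $v_i$ is
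orthogonal to $\Lambda$, then $z-x$ and $z-s$ both satisfy the $i$-th inequality,
so $z-s'$ does too. Otherwise $kB$ has width at least $k$ with respect to $v_i$.
The centroid of a convex body of dimension at most $d$ is at least $1/(d+1)$ of
the width away from a supporting hyperplane. So
$\la c,v_i\ra\geq h_{kB}(v_i)+d\delta$, and
\[
\la z-s',v_i\ra\geq h_{P_1}(v_i)+\la c,v_i\ra-d\delta\geq h_P(v_i).\qedhere
\]
\end{proof}

Theorem \ref{thm:any} will follow by induction over faces. The next two lemmas
provide the start and the inductive step.

\begin{lem}\label{lem:polygon}
If $d=2$, every ample polygon $P$ other than a unimodular triangle is good.
\end{lem}

\begin{proof}
Let $Q$ be nef and $z\in P+Q$. Given an edge of $P$ of length one, choose
coordinates in which it is $[0,1]\times\{0\}$ and the adjacent edges have
directions $(0,1)$ and $(a,1)$. Then $a\geq-1$, and $a=-1$ only for the
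unimodular triangle. If $a\geq1$, then $P$ contains the segment from $(0,1)$ to
$(2,1)$.

Suppose that $a=0$ for some such edge. Then
$P=\{0\leq x_1\leq1,\ 0\leq x_2\leq\ell(x_1)\}$, where $\ell$ is an integral
affine function with $\ell\geq1$ on $[0,1]$. After a translation,
$Q=\{0\leq x_1\leq m,\ 0\leq x_2\leq\ell'(x_1)\}$, where $\ell'$ is integral, has
the same slope as $\ell$, and is non-negative on $[0,m]$. Choose an integer
$j\in[0,m]$ with $z_1-j\in[0,1]$. Then $0\leq z_2\leq\ell(z_1-j)+\ell'(j)$, so
there is an integer $j'\in[0,\ell'(j)]$ with $z-(j,j')\in P$.

In the remaining case, $P$ contains a translate of $[0,2u]$ for each of its edge
vectors $u$. Regard $P$, $Q$ and $z$ as lying in $M_{\R}\oplus\R$, so that
$\Gamma=Q$. Triangulate $Q$ by Lemma \ref{lem:tri}, or by primitive segments if
it is a segment. Then $(*)$ holds for $\xi=(\xi',t)$. Indeed, if $\xi'=0$ it
follows from \eqref{eq:edges} and Lemma \ref{lem:tri}, and if $\xi'\neq0$ we can
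take $y-\s\subset P^{\xi'}$ by \eqref{eq:edges}. If $z$ were not in $P+S$, we
could choose all the $\xi_s$ in $N_{\R}\oplus0$, contradicting Lemma
\ref{lem:degree}.
\end{proof}

\begin{lem}\label{lem:step}
Let $P_1$ be an ample polytope whose facets are good, as polytopes for the
invariant divisors of $X$. Let $B$ be nef and not a point. Then $P=P_1+kB$ is
good for all integers $k\geq d(d+1)\delta$.
\end{lem}

\begin{proof}
Suppose that $z\in P+Q$ and $z\notin P+S$. The boundary of $P_1+Q$ is the union
of the sets $P_1^{v_i}+Q^{v_i}$, so it lies in $P_1+S$. Thus the convex set
$z-kB$ meets $P_1+Q$ but misses its boundary, and is therefore contained in it.
In the notation of Lemma \ref{lem:round}, $z\in P_1+c+Q$. Since $\Lambda\neq0$,
the affine space $z-c+\Lambda$ does meet the boundary, so $z\in P+S+\Lambda$.
This contradicts Lemma \ref{lem:round}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
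We show that the polytope $P$ of $\L$ is good. Curves are trivial and surfaces
are covered by Lemma \ref{lem:polygon}, so let $d\geq3$. Fix nef polytopes
$B_1,\dots,B_m$, none of them a point, whose classes generate the nef cone. A
class is ample if and only if it is a combination of the $B_j$ with all
coefficients positive. Put $k=d(d+1)\delta$ and $t=(d-2)k+1$, and take $C(X)$
larger than $(t\sum B_j)^3\cdot V$ for all invariant threefolds $V$.

Write the class of $\L$ as $\sum\lambda_jB_j$ with all $\lambda_j>0$, and let $B$
be the sum of those $B_j$ for which $\lambda_j>t$. Then $P=P_0+tB$ with $P_0$
ample. If the class of $B$ were trivial on an invariant threefold $V$, we would
have $\L^3\cdot V<C(X)$. So it is non-trivial on every invariant subvariety of
dimension at least three.

For $2\leq r\leq d$, put $P_r=P_0+((r-2)k+1)B$, so that $P_d=P$. We claim that
the $r$-dimensional faces of $P_r$ are good. If a face of $P_2$ were a unimodular
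triangle, the corresponding face of $B$ would be a point. Then $P$ would have
such a face too, contrary to the hypothesis on surfaces. So the claim for $r=2$
follows from Lemma \ref{lem:polygon}. To pass from $r-1$ to $r$, apply Lemma
\ref{lem:step} on each invariant subvariety of dimension $r$. Its constant
$\delta$ is at most that of $X$, as one sees by adjoining the generators of the
corresponding cone to each determinant.
\end{proof}

\section{}

In this section $d=3$. Facets which are unimodular triangles are not good, and we
get around them by using the layer of $P$ next to each facet.

Given an edge of an ample polytope $P$, we can choose coordinates in which it is
$[0,\ell e_1]$, the edges at $0$ have directions $e_1,e_2,e_3$, and the edges at
$\ell e_1$ have directions $-e_1$, $e_2+ae_1$, $e_3+be_1$ with $a\leq b$. The
integers $a,b$ depend only on the corresponding cone of $\Delta$. Four of the
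facets of $P$ are then given by
\[
x_1\geq0,\quad x_2\geq0,\quad x_3\geq0,\quad x_1\leq\ell+ax_2+bx_3.
\]
We say that $P$ is \emph{thin} if some edge has $\ell=1$ and $a,b\leq0$. The
following is a case of Ikeda's result on projective bundles \cite{ikeda}.

\begin{lem}\label{lem:thin}
If $P$ is thin and $Q$ is nef, then $(P,Q)$ has no holes.
\end{lem}

\begin{proof}
We have $a,b\in\{-1,0\}$. Suppose that $r-1$ of them equal $-1$, and let $\pi$ be
the projection to the first $r$ coordinates. Then $\pi(P)$ is the standard
$r$-simplex, whose facets pull back to facets of $P$. Every vertex of $P$ lies
over a vertex of the simplex. As $P$ is simple, it is joined by an edge to each
of the fibres over the other $r$ vertices. So these $r+1$ fibres have the same
normal fan, and $X$ is a $\PP^r$-bundle over a smooth toric variety $Y$ of
dimension $3-r$.

It follows that $\pi(Q)$ is a translate of a non-negative integer multiple of the
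simplex. The fibre $Q_m$ over a lattice point $m\in\pi(Q)$ is cut out by the
remaining inequalities, whose constants are integral affine functions of $m$. It
is nef for $Y$, since this holds when $m$ is a vertex. Likewise $P_{m'}$ is ample
for $Y$, and $(P+Q)_{m'+m}=P_{m'}+Q_m$. Every lattice point of $\pi(P+Q)$ has the
form $m'+m$. Since $\dim Y\leq2$, the pair $(P_{m'},Q_m)$ has no holes by
\cite[Theorem 1]{fak}.
\end{proof}

\begin{lem}\label{lem:layer}
If $P$ is ample and not thin, then the layer
\[
P[i]=\{p\in P\mid \la p,v_i\ra\leq h_P(v_i)+1\}
\]
contains a translate of $[0,2u]$ for every edge vector $u$ of the facet
$P^{v_i}$.
\end{lem}

\begin{proof}
Use the coordinates above, so that $u=\pm e_1$ and the facet lies in $\{x_2=0\}$
or $\{x_3=0\}$. If $\ell\geq2$, the edge itself suffices. Otherwise $b\geq1$, and
we take the segment from $e_3$ to $e_3+2e_1$.
\end{proof}

\begin{lem}\label{lem:largeL}
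Let $P_1$ be ample and not thin, let $B$ be nef and not a point, and let
$P=P_1+12\delta B$. Then $(P,Q)$ has no holes for any nef $Q$.
\end{lem}

\begin{proof}
Suppose that $z$ is a hole. By \cite[Theorem 1]{fak}, applied to the invariant
divisors, $z$ lies on no facet of $P+Q$. Hence
\begin{equation}\label{eq:interior}
\la z,v_i\ra\geq h_P(v_i)+h_Q(v_i)+1\quad\text{for all } i.
\end{equation}

Triangulate $\Gamma$ by cutting the edges of $Q$ into primitive segments and
applying Lemma \ref{lem:tri} to the two-dimensional faces. We verify $(*)$ for a
simplex $\s\subset Q^\xi$. If $\dim Q^\xi\leq1$, we can take $y-\s\subset P^\xi$
by \eqref{eq:edges}, and then $\la y,\xi\ra=h_{P+Q}(\xi)\leq\la z,\xi\ra$. If
$\dim Q^\xi=2$, then $\xi$ is a positive multiple of some $v_i$. Since $P$ is not
thin, \eqref{eq:edges} and Lemmas \ref{lem:tri} and \ref{lem:layer} give a point
$y$ with $y-\s\subset P[i]$. Then $\la y,v_i\ra\leq\la z,v_i\ra$ by
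\eqref{eq:interior}. The same reasoning shows that $P_1$ contains a translate of
$-\s$ for every simplex $\s$.

Let $c$ and $\Lambda$ be as in Lemma \ref{lem:round}. If $z\notin P+S+\Lambda$,
we can separate each point $z-s$ from $P+\Lambda$, and so choose all the $\xi_s$
orthogonal to $\Lambda$. This contradicts Lemma \ref{lem:degree}. So
$z\in P+S+\Lambda$.

Next suppose that $z\notin P_1+c+Q$. Choose $\eta\in N_{\R}$ which is strictly
larger at $z$ than anywhere on $P_1+c+Q$. Since $z$ is a hole, there exist
$\xi_s$ as in Lemma \ref{lem:degree}, and $\eta$ is a non-negative combination of
those belonging to one simplex $\s$. Take $y$ with $y-\s\subset P_1+c\subset P$.
By \eqref{eq:fit}, $\la z,\eta\ra<\la y,\eta\ra$. This is impossible, because
$y\in P_1+c+Q$.

Both hypotheses of Lemma \ref{lem:round} therefore hold, and $z$ is not a hole.
\end{proof}

Lemma \ref{lem:largeL} leaves only finitely many $\L$ to consider. To let $\M$
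vary for each of these, we need a statement near the vertices of a nef polytope,
with no hypothesis on the size of $P$.

\begin{lem}\label{lem:local}
Let $P$ be ample and not thin. Let $b$ be a vertex of a nef polytope $B$, and let
$K$ be the cone generated by $B-b$. Then
\[
(P+K)\cap M=(P\cap M)+(K\cap M).
\]
\end{lem}

\begin{proof}
Put $T=P+K$. The vertices of $T$ are vertices of $P$, so they are lattice points.
Let $y\in T\cap M$. Since $K$ is pointed, $R=K\cap(y-T)$ is a polytope. We may
subtract from $y$ a lattice point of $R$ that maximises a linear form positive on
$K\setminus\{0\}$. So we may assume that
\begin{equation}\label{eq:minimal}
y-m\notin T\quad\text{for all non-zero } m\in K\cap M,
\end{equation}
and we have to show that $y\in P$.

If not, choose $\varphi\in N_{\R}$ which is strictly larger at $y$ than anywhere
on $P$. Let $x$ be a vertex of $R$ at which $\varphi$ is maximal. By linear
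programming duality, $\varphi=\psi-\xi$, where $\psi$ attains its minimum over
$T$ at $y-x$, and $\xi$ is non-negative on $K$ and zero at $x$. We claim that
there is a point $p$ with
\begin{equation}\label{eq:p}
p\in P,\qquad p+x\in P,\qquad \la p,\xi\ra\leq\la y,\xi\ra .
\end{equation}
This will contradict the choice of $\varphi$, because
\[
\la p+x,\varphi\ra=\la p,\psi\ra+\la x,\psi\ra-\la p,\xi\ra
\geq\la y-x,\psi\ra+\la x,\psi\ra-\la y,\xi\ra=\la y,\varphi\ra .
\]

Let $K_0$ be the face of $K$ containing $x$ in its relative interior. Then $\xi$
vanishes on $K_0$. Since $y-x\in T$ and $T+K=T$, condition \eqref{eq:minimal}
shows that $x-m\notin K$ for all non-zero $m\in K\cap M$.

If $\dim K_0\leq1$, then either $x=0$, or $x=\nu u$ with $0<\nu<1$ and $u$ an
edge vector of $B^\xi$. By \eqref{eq:edges}, we can take both $p$ and $p+x$ in
$P^\xi$. Then $\la p,\xi\ra=h_P(\xi)\leq\la y,\xi\ra$.

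If $\dim K_0=3$, then $R$ and $y-T$ agree near $x$, so $y-x$ is a vertex of $T$.
Thus $x$ is a non-zero lattice point, which \eqref{eq:minimal} excludes.

Finally, let $\dim K_0=2$. The corresponding face of $B$ is $B^{v_i}$ for some
$i$, and we may choose $i$ so that $\xi$ is a non-negative multiple of $v_i$. If
$\la y,v_i\ra=h_P(v_i)$, then $R$ lies in the plane $v_i^\perp$ and agrees near
$x$ with a face of $y-T$. Again $y-x$ would be a vertex of $T$. Hence
$\la y,v_i\ra\geq h_P(v_i)+1$. Now $x=\nu u+\nu'u'$, where $u,u'$ are the edge
vectors of $B^{v_i}$ generating $K_0$, and $0<\nu,\nu'<1$. By \eqref{eq:edges},
Lemma \ref{lem:layer} and convexity, $P[i]$ contains a translate of
$[0,u]+[0,u']$. So we can take $p$ and $p+x$ in $P[i]$, and \eqref{eq:p} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $P$, $Q$ and $B$ be the polytopes of $\L$, $\M$ and $\B$. We first show that
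each of (a) and (b) implies surjectivity. By Lemma \ref{lem:thin}, we may assume
that $P$ is not thin.

In case (a), $P=P_0+(12\delta+1)B$ with $P_0$ ample. Put $P_1=P_0+B$. An edge of
$P_1$ of length one receives no contribution from $B$, so the corresponding edge
of $P$ also has length one. Hence $P_1$ is not thin, and Lemma \ref{lem:largeL}
applies.

In case (b), $Q=Q_1+4wB$, where $Q_1$ is nef and $w=w(\L)$. Let $z$ be a lattice
point of $P+Q$, and choose $b'\in B$ with $z\in P+Q_1+4wb'$. Write $b'$ as a
convex combination of at most four vertices of $B$, and let $b$ be one whose
coefficient is at least $1/4$. Let $K$ be the cone generated by $B-b$.

By Lemma \ref{lem:largeL}, $z+12\delta b$ is not a hole of $(P+12\delta B,Q)$. So
there is $s\in S$ with $z-s\in P+12\delta(B-b)\subset P+K$. By Lemma
\ref{lem:local}, $z-s=p+m$ with $p\in P\cap M$ and $m\in K\cap M$. We check that
$z-p\in Q$. If $b\in B^{v_i}$, then $v_i$ is non-negative on $K$, and
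$\la z-p,v_i\ra=\la s+m,v_i\ra\geq h_Q(v_i)$. Otherwise
$\la b,v_i\ra\geq h_B(v_i)+1$, so $\la b',v_i\ra\geq h_B(v_i)+1/4$, and
\[
\la z,v_i\ra\geq h_P(v_i)+h_Q(v_i)+w\geq\la p,v_i\ra+h_Q(v_i).
\]
Thus $z$ is not a hole.

To conclude, let $\B_1,\dots,\B_r$ be non-trivial globally generated line bundles
whose classes generate the nef cone, and suppose that $\mu(\L,\M)$ is not
surjective. Write the classes of $\L$ and $\M$ as $\sum\lambda_j\B_j$ and
$\sum\lambda_j'\B_j$, with all $\lambda_j>0$ and $\lambda_j'\geq0$. By (a), we
have $\lambda_j\leq12\delta+1$ for all $j$, which leaves finitely many $\L$. By
(b), we have $\lambda_j'<4w(\L)$ for all $j$, which leaves finitely many $\M$ for
each $\L$.
\end{proof}

Two examples show that the hypotheses of Theorem \ref{thm:three} are needed.
First, let $Q$ be the triangle with vertices $0,e_1,e_2$, and let
$P=Q+[0,k(1,1,3)]$ with $k\geq1$. The normal fan of $P$ is independent of $k$ and
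refines that of $Q$. But $P$ has no lattice point with $x_3=1$, so $(1,1,1)$ is a
hole. A singular threefold can therefore carry infinitely many exceptional pairs.

Secondly, in contrast with the case of surfaces \cite[Theorem 2]{fak}, the
cokernel is not bounded if $\M$ is only assumed to have a non-zero section. Let
$X$ be the product of $\PP^1$ with the blow-up of $\PP^2$ at a point, let $H$ be
the class of a line, and let $E$ be the exceptional curve. For
$\L=\O(1)\boxtimes\O(2H-E)$ and $\M=\O(k)\boxtimes\O(E)$ with $k\geq0$, the
cokernel has dimension $k+2$.

\end{document}
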